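\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\rbar}{\overline{r}}
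\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\ebar}{\overline{\epsilon}}
\newcommand{\psibar}{\overline{\psi}}
\newcommand{\Qbar}{\overline{\bQ}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Symmetric powers and connectedness]{Symmetric power functoriality and the connectedness of a Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Newton and Thorne on the symmetric power liftings of Hilbert modular forms of regular weight. An elementary connectedness theorem, for Hecke algebras with prescribed supercuspidal types, reduces the problem for all forms to the problem for a single form. No case of tensor product functoriality is needed.
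\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our purpose is to give a short proof of the following theorem of Newton and Thorne \cite{NT22}.

\begin{introthm}\label{thm_main}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\bA_F)$, where $F$ is a totally real field. Assume that $\pi$ does not have CM and that $\pi_\infty$ is essentially square-integrable. Then for every $n \geq 2$ there is a cuspidal automorphic representation $\Pi$ of $\GL_n(\bA_F)$ satisfying
\[ \rec_{F_v}(\Pi_v) \cong \Sym^{n-1} \circ \rec_{F_v}(\pi_v) \]
at every place $v$ of $F$.
\end{introthm}

In classical terms, this covers all non-CM cuspidal Hilbert eigenforms with weights $k_v \geq 2$. The essential case is the one where $\pi$ is regular algebraic. Then $\pi$ has Galois representations $r_{\pi, \iota}$, and the problem is to show that $\Sym^{n-1} r_{\pi, \iota}$ is automorphic. We write $\SP_n$ for the assertion that this is so for all totally real $F$ and all such $\pi$.

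\subsection*{The proof in \cite{NT22}}
Newton and Thorne follow a programme of Clozel and Thorne \cite{CT14}. One writes $n = p + r$, with $p$ prime and $0 < r < p$. Modulo $p$, the symmetric power then has two constituents, one of which is a tensor product of dimension $2r$. If both are automorphic, one concludes using Thorne's level-raising theorem \cite{Tho24} and the automorphy lifting theorem of Allen, Newton and Thorne \cite{ANT20}.

Most of \cite{NT22} is spent on the tensor product. An untwisted version is treated first, by comparing four deformation problems with the help of a Breuil--M\'ezard theorem for division algebras. A new lifting theorem for tensor products is then proved by patching. Finally, that theorem is applied at the ramified primes of the coefficient field of $\pi$, in order to conjugate one of the two factors.

\subsection*{Chains of congruences}
There is another natural approach. One proves the theorem for a single convenient form, and joins every other form to that one by a chain of congruences. This is how Dieulefait treated base change from $\bQ$ \cite{Die12}, using the good-dihedral primes of Khare and Wintenberger \cite{KW09} to keep the residual images large.

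Over a totally real field, the approach was proposed by Dieulefait and Pacetti \cite{DP14}, whose paper is the closest in spirit to this one. Mazur had deduced the connectedness of the Hecke algebra of prime level from the indecomposability of a polarized Jacobian \cite[Ch.~II, \S 10]{Maz77}. Dieulefait and Pacetti adapt his argument to show that any two Hilbert modular forms are joined by congruences. However, it gives no control over the residual representations met along the way, so one cannot apply lifting theorems. They leave the existence of usable chains as a conjecture.

\subsection*{What is new in this paper}
We prove that the Hecke algebra stays connected when suitable supercuspidal types are imposed (Theorem \ref{thm_connected}). The reason is simple. On a quaternion division algebra, a depth zero supercuspidal type is a \emph{character} of the unit group. The corresponding space of forms on a definite quaternion algebra therefore has an orthogonal basis of delta functions, in which the Hecke operators are integral. An idempotent of the Hecke algebra is an orthogonal projection, and so are its Galois conjugates. Its diagonal entries are thus algebraic integers with all conjugates in $[0, 1]$, and this forces it to be diagonal. Strong approximation then forces it to be $0$ or $1$.

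We can choose the types so that every form in the space has large residual image in every characteristic, and is non-ordinary at all small primes. Existing lifting theorems then apply to every congruence in the space, and we obtain the following.

\begin{introthm}\label{thm_all_or_none}
Fix a totally real field $F$ and an integer $n \geq 2$. If $\Sym^{n-1} r_{\pi, \iota}$ is automorphic for one non-CM, regular algebraic, cuspidal automorphic representation $\pi$ of $\GL_2(\bA_F)$, then it is automorphic for all of them.
\end{introthm}

It remains to find one form, and we may do so after a soluble extension of $F$. As in \cite{NT21a}, we take a form congruent to a theta series. Over the CM field of the theta series, its residual symmetric power in degree $n$ is the sum of a character and a twist of the one in degree $n-1$. The results of \cite{Tho24} and \cite{ANT20} apply directly, and we get $\SP_{n-1} \Rightarrow \SP_n$.

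The proof still rests on deep published theorems, which we state where they are needed. They are ones that \cite{NT22} also quotes, together with \cite[Theorem 2.1]{NT21b}, of which \cite{NT22} proves a variant. We use them exactly as they stand: there are no tensor products, no computations with deformation rings, and no patching arguments below. We use no result of \cite{NT22}, and we do not assume the case $F = \bQ$ of Theorem \ref{thm_main}.

\subsection{Organization}
In \S \ref{sec_lifting} we collect the results that allow us to create congruences and to pass along them. The connectedness theorem is proved in \S \ref{sec_connected}, and Theorem \ref{thm_all_or_none} in \S \ref{sec_propagation}. We construct the single form in \S \ref{sec_seed}, and finish the proof in \S \ref{sec_end}.

\subsection{Notation}
Our normalizations are those of \cite{NT22}. For a finite place $v$ of a number field $F$, we write $k(v)$ for the residue field, $q_v$ for its cardinality, $\varpi_v$ for a uniformizer, $I_{F_v} \subset G_{F_v}$ for the inertia and decomposition groups, and $\Frob_v$ for a geometric Frobenius, which corresponds to $\varpi_v$ under class field theory. The $p$-adic cyclotomic character is $\epsilon$, and its Hodge--Tate weight is $-1$. A bar over a global Galois representation denotes its semisimplified reduction. A \emph{soluble extension} is a tower of cyclic extensions.

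The abbreviations RAESDC and RACSDC stand for regular algebraic and cuspidal, and respectively essentially self-dual (over a totally real field) or conjugate self-dual (over a CM field). Given such a representation $\Pi$ of $\GL_n(\bA_F)$ and an isomorphism $\iota : \Qbar_p \to \bC$, we have a Galois representation $r_{\Pi, \iota}$. At each finite place $v$, its Frobenius-semisimple Weil--Deligne representation is $\iota^{-1} \rec_{F_v}(\Pi_v |\cdot|^{(1-n)/2})$; see \cite{Car12, Car14}. The same notation is used for regular algebraic isobaric sums of conjugate self-dual cuspidal representations. Weight $0$ means that the Hodge--Tate weights are $0, \dots, n-1$ for every embedding. If $\Pi$ has weight $0$ and is unramified above $p$, then it is $\iota$-ordinary precisely when, for each $v | p$, the Frobenius eigenvalues of this Weil--Deligne representation have the same valuations as $1, q_v, \dots, q_v^{n-1}$.

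By a \emph{form} over a totally real field $F$ we mean a regular algebraic, cuspidal automorphic representation $\pi$ of $\GL_2(\bA_F)$. It has \emph{CM} if it is isomorphic to its twist by a non-trivial character. It is \emph{normalized} if it has weight $0$ and trivial central character; then $\det r_{\pi, \iota} = \epsilon^{-1}$, and $\pi$ corresponds to a Hilbert modular form of parallel weight $2$. Two forms are \emph{congruent} if $\rbar_{\pi, \iota} \cong \rbar_{\pi', \iota}$ for some $p$ and $\iota$.

\section{Lifting theorems and congruences}\label{sec_lifting}

Fix an integer $n \geq 2$. We say that a non-CM form $\pi$ \emph{lifts} if $\Sym^{n-1} r_{\pi, \iota} \cong r_{\Pi, \iota}$ for some RAESDC representation $\Pi$. By the Chebotarev density theorem, this does not depend on $p$ or $\iota$. For non-CM forms $\pi$, $\pi'$, possibly over different fields, we write
\[ \pi \approx \pi' \]
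to mean that either both lift or neither does.

For $p \geq 5$, we call $\rbar_{\pi, \iota}$ \emph{large} if its image contains a conjugate of $\SL_2(\bF_p)$. This implies that $\pi$ is non-CM. Since $\SL_2(\bF_p)$ is perfect, largeness is preserved by restriction to any soluble extension. The next lemma is standard.

\begin{lemma}\label{lem_standard}
Let $\pi$ be a non-CM form over a totally real field $F$.
\begin{enumerate}
\item For all but finitely many $p$, the representation $\rbar_{\pi, \iota}$ is large for every $\iota : \Qbar_p \to \bC$.
\item If $E / F$ is a soluble totally real extension, then the base change $\pi_E$ is a non-CM form, and $\pi_E \approx \pi$. If $K / F$ is a quadratic CM extension and $\Sym^{n-1} r_{\pi, \iota}|_{G_K}$ is automorphic, then $\pi$ lifts.
\item Given finite Galois extensions of $F_v$ at finitely many finite places $v$, there is a soluble totally real Galois extension of $F$ having these as its completions above those places.
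\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is \cite[Proposition 3.8]{Dim05}, and part (3) is \cite[Lemma 4.1.2]{CHT08}. By (1), we can choose $\iota$ so that $\Sym^{n-1} r_{\pi, \iota}$ is irreducible over every soluble extension. Part (2) is then soluble base change and descent \cite[Lemma 2.2.2]{BLGGT}.
\end{proof}

We will pass along congruences using two theorems, one for large primes and one for small primes. The first involves potential diagonalizability \cite[\S 1.4]{BLGGT}. This property is preserved by restriction to finite extensions and by symmetric powers. For $p$ odd and $v | p$, it holds for $r_{\pi, \iota}|_{G_{F_v}}$ in each of the following cases:
\begin{itemize}
\item $\pi$ has weight $0$ and $\pi_v$ is not a twist of the Steinberg representation \cite[Lemma 4.4.1]{GK14};
\item $F_v / \bQ_p$ and $\pi_v$ are unramified, and the Hodge--Tate weights for each embedding differ by at most $p - 2$ \cite[\S 1.4]{BLGGT}.
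\end{itemize}

\begin{theorem}[Barnet-Lamb--Gee--Geraghty--Taylor]\label{thm_large_p}
Let $p > 2n + 2$, and let $\pi, \pi'$ be forms over $F$ such that $\rbar_{\pi, \iota} \cong \rbar_{\pi', \iota}$ is large. If $r_{\pi, \iota}$ and $r_{\pi', \iota}$ are potentially diagonalizable at each place above $p$, then $\pi \approx \pi'$.
\end{theorem}

This is \cite[Theorem 4.2.1]{BLGGT}, applied to the symmetric powers over a quadratic CM extension $K / F$ with $\zeta_p \notin K$. Its irreducibility hypothesis holds because $\rbar_{\pi, \iota}|_{G_{K(\zeta_p)}}$ is large and $p > n$.

\begin{theorem}[Newton--Thorne, {\cite[Theorem 2.1]{NT21b}}]\label{thm_small_p}
Let $p$ be any prime, and let $\pi, \pi'$ be non-CM forms over $F$ of weight $0$ such that $\rbar_{\pi, \iota} \cong \rbar_{\pi', \iota}$. Assume the following.
\begin{enumerate}
\item Up to conjugacy, the projective image of $\rbar_{\pi, \iota}$ lies between $\PSL_2(\bF_{p^a})$ and $\PGL_2(\bF_{p^a})$, where $p^a > \max(5, 2n-1)$.
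\item Neither $r_{\pi, \iota}$ nor $r_{\pi', \iota}$ is ordinary at any place $v | p$.
\item For $v \nmid p$, $\pi_v$ is a twist of the Steinberg representation if and only if $\pi'_v$ is.
\end{enumerate}
Then $\pi \approx \pi'$.
\end{theorem}

Condition (2) holds if $\pi_v$ and $\pi'_v$ are supercuspidal for each $v | p$, because an ordinary representation has a reducible Weil--Deligne representation. We will use supercuspidal representations of the following kind.

\begin{defn}
Let $v$ be a finite place of $F$, let $t$ be an odd prime dividing $q_v + 1$, and let $k'(v)$ be the quadratic extension of $k(v)$. A \emph{type of order $t$} at $v$ is a character $\chi_v : k'(v)^\times \to \bC^\times$ of order $t$. We also view $\chi_v$ as a character of $I_{F_v}$, by class field theory for the unramified quadratic extension of $F_v$. We say that $\pi_v$ \emph{has type} $\chi_v$ if $\rec_{F_v}(\pi_v)|_{I_{F_v}} \cong \chi_v \oplus \chi_v^{-1}$.
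\end{defn}

A type is trivial on $k(v)^\times$, since $t \nmid q_v - 1$. Frobenius interchanges the distinct characters $\chi_v$ and $\chi_v^{-1} = \chi_v^{q_v}$. So if $\pi_v$ has type $\chi_v$, then its parameter is irreducible and $\pi_v$ is supercuspidal.

The last result of this section creates all the congruences that we need on $\GL_2$.

\begin{proposition}\label{prop_prescribe}
Let $t \geq 7$ be a prime, let $\iota : \Qbar_t \to \bC$ be an isomorphism, and let $\pi$ be a form over $F$. Suppose that $\rbar = \rbar_{\pi, \iota}$ has determinant $\ebar^{-1}$ and is irreducible on $G_{F(\zeta_t)}$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $\pi$ is normalized and unramified above $t$;
\item[(b)] $\rbar|_{G_{F_v}}$ is trivial for each $v | t$.
\end{enumerate}
Let $\Sigma = \Sigma_{\mathrm{St}} \sqcup \Sigma_{\mathrm{sc}}$ be a finite set of prime-to-$t$ places, containing every prime-to-$t$ place where $\rbar$ ramifies. For $v \in \Sigma_{\mathrm{St}}$, suppose that $\rbar|_{G_{F_v}}$ is trivial. For $v \in \Sigma_{\mathrm{sc}}$, let $\chi_v$ be a type such that either
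\begin{enumerate}
\item[(i)] $\pi$ is normalized and $\pi_v$ has type $\chi_v$, or
\item[(ii)] $\chi_v$ has order $t$ and $\rbar|_{G_{F_v}}$ has semisimplification $1 \oplus \ebar$.
\end{enumerate}
Then there is a normalized form $\pi'$ with $\rbar_{\pi', \iota} \cong \rbar$ which is unramified outside $\Sigma$, is Steinberg at each $v \in \Sigma_{\mathrm{St}}$, and has type $\chi_v$ at each $v \in \Sigma_{\mathrm{sc}}$. In case \textup{(a)}, if $\pi$ is $\iota$-ordinary, then $\pi'$ can be taken to be $\iota$-ordinary.
\end{proposition}
\begin{proof}
We use the following theorem of Gee \cite[3.1.5--3.1.7]{Gee11}. At each place in $\Sigma$ or above $t$, choose an irreducible component of a local lifting ring with determinant $\epsilon^{-1}$ and fixed inertial type, potentially Barsotti--Tate if $v | t$. Assume that $\rbar$ has a modular lift which is potentially Barsotti--Tate above $t$, and potentially ordinary wherever the chosen component is. Then $\rbar$ has a modular lift of determinant $\epsilon^{-1}$ which lies on all the chosen components and is unramified elsewhere.

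Above $t$, we take the Barsotti--Tate component containing $r_{\pi, \iota}|_{G_{F_v}}$ in case (a), and one containing $1 \oplus \epsilon^{-1}$ in case (b). In case (a), $\pi$ itself verifies Gee's assumption, and ordinarity is constant on the component. In case (b), \cite[Theorem 2.1.2]{BLGG13} provides a modular lift of $\rbar$ which is ordinary and potentially Barsotti--Tate at every place above $t$.

At $v \in \Sigma_{\mathrm{St}}$ we have $q_v \equiv 1 \bmod t$. We take the component containing the extension of $\epsilon^{-1}$ by $1$ given by $t$ times the Kummer cocycle of $\varpi_v$. Then $\pi'_v$ is a twist of the Steinberg representation by a character of order at most $2$. This character is trivial, because $\rbar|_{G_{F_v}}$ is trivial and $t$ is odd.

At $v \in \Sigma_{\mathrm{sc}}$ we need a lift of type $\chi_v$ and determinant $\epsilon^{-1}$. In case (i) we use $r_{\pi, \iota}|_{G_{F_v}}$. In case (ii), let $F'_v / F_v$ be the unramified quadratic extension, with character $\delta$; then $\overline{\delta} = \ebar$. Extend $\iota^{-1} \chi_v$ to a character $\theta$ of $(F'_v)^\times$, of order $t$ and trivial on $F_v^\times$. The representation $\Ind_{G_{F'_v}}^{G_{F_v}} \theta$ is irreducible, with determinant $\delta$. Twist it by the residually trivial square root of $\delta \epsilon^{-1}$. The obvious lattice then has reduction $1 \oplus \ebar$. By Ribet's lemma \cite[Proposition 2.1]{Rib76}, other lattices give non-split extensions of these two characters, in either order. Such an extension is unique up to isomorphism, as $H^1(G_{F_v}, \mu_t) = F_v^\times / (F_v^\times)^t$ has order $t$. So one of these lattices lifts $\rbar|_{G_{F_v}}$.
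\end{proof}

\section{A connectedness theorem}\label{sec_connected}

This section contains the main new argument. It makes no use of lifting theorems.

\begin{theorem}\label{thm_connected}
Let $E$ be a totally real field, and let $t_1, t_2 \geq 5$ be distinct primes unramified in $E$. Let $\Sigma$ be a non-empty finite set of finite places of $E$, with $\# \Sigma + [E : \bQ]$ even. For each $v \in \Sigma$, fix a type $\chi_v$ of order $t_1$ or $t_2$. Let $\cA$ be the set of normalized forms over $E$ which are unramified outside $\Sigma$ and have type $\chi_v$ at each $v \in \Sigma$. Assume that:
\begin{enumerate}
\item there is a finite place $u \notin \Sigma$ with $q_u + 1 < \min(t_1, t_2)$;
\item no element of $\cA$ has CM.
\end{enumerate}
Then any two elements of $\cA$ are joined by a finite sequence of elements of $\cA$, each congruent to the next.
\end{theorem}

Write $\mu$ for the group of complex roots of unity of order dividing $t_1 t_2$. The role of hypothesis (1) is to prevent cancellation in the Hecke operator at $u$, by way of the following well-known fact.

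\begin{lemma}\label{lem_roots}
A non-empty sum of fewer than $\min(t_1, t_2)$ elements of $\mu$ is non-zero.
\end{lemma}
\begin{proof}
Group the terms as $\sum_{j = 0}^{t_1 - 1} c_j \zeta_{t_1}^j$, where each $c_j$ is a sum of roots of unity of order dividing $t_2$. At least one $c_j$ is an empty sum. If the total vanishes, then all the $c_j$ are equal, because the cyclotomic polynomial of order $t_1$ is irreducible over $\bQ(\zeta_{t_2})$. So they all vanish. But a non-empty $c_j$ is congruent modulo $1 - \zeta_{t_2}$ to its number of terms, which is not divisible by $t_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_connected}]
Let $D$ be the quaternion algebra over $E$ ramified exactly at $\Sigma$ and the infinite places. Put $G = (D \otimes_E \bA_E^\infty)^\times$, let $Z$ be its centre, and let $U = \prod_v U_v \subset G$ be the unit group of a maximal order. We identify $U_v$ with $\GL_2(\cO_{E_v})$ for $v \notin \Sigma$. For $v \in \Sigma$, the maximal order of $D_v$ has residue field $k'(v)$, so $\chi_v$ is a character of $U_v$, trivial on $\cO_{E_v}^\times$. The product of the $\chi_v$ therefore extends to a character $\chi : ZU \to \mu$ trivial on $Z$. Define
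\[ \cS(\chi) = \{ f : D^\times \backslash G \to \bC \mid f(gk) = \chi(k) f(g) \text{ for all } k \in ZU \}. \]
For $v \notin \Sigma$, let $T_v$ be the Hecke operator attached to $U_v \diag(\varpi_v, 1) U_v$. Since $Z$ acts trivially, these commuting operators are self-adjoint for the $L^2$ inner product on $D^\times Z \backslash G$.

For $v \in \Sigma$, an irreducible representation of $D_v^\times$ contains $\chi_v$ exactly when its Jacquet--Langlands transfer has type $\chi_v$ \cite[\S\S 54--56]{BH06}. No one-dimensional automorphic representation contributes to $\cS(\chi)$, as such a representation would be quadratic. The global Jacquet--Langlands correspondence thus gives
\[ \cS(\chi) = \bigoplus_{\pi \in \cA} \cS(\chi)_\pi. \]
Each summand is non-zero, and $T_v$ acts on $\cS(\chi)_\pi$ by a scalar $a_v(\pi)$, equal to $\iota \tr r_{\pi, \iota}(\Frob_v)$ when $v \nmid p$.

\medskip
\emph{Step 1: an orthogonal integral basis.} Let $X = D^\times \backslash G / ZU$, a finite set, and choose representatives $g_x$ for its elements. The group $(g_x^{-1} D^\times g_x \cap ZU) / E^\times$ is finite, since $D$ is definite. It has no element of order $t_i$. Indeed, the ratio of the eigenvalues of such an element would be a primitive root of unity $\zeta$ of order $t_i$ with $\zeta + \zeta^{-1} \in E$, whereas $t_i \geq 5$ is unramified in $E$. So $\chi$ is trivial on this group.

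There is therefore a unique $f_x \in \cS(\chi)$ supported on the double coset $x$ and satisfying $f_x(g_x) = 1$. Its non-zero values lie in $\mu$. The $f_x$ form an orthogonal basis of $\cS(\chi)$, in which each $T_v$ has entries in $\bZ[\mu]$. In particular $\cA$ is finite, and the $a_v(\pi)$ all lie in the ring of integers $\cO_L$ of some number field $L \subset \bC$ containing $\mu$.

\medskip
\emph{Step 2: an idempotent.} Suppose that the theorem is false. Then $\cA = \cA_0 \sqcup \cA_1$, where both parts are non-empty and no element of one is congruent to an element of the other. Let $\bT$ be the $\cO_L$-algebra of endomorphisms of $\cS(\chi)$ generated by the $T_v$. Each $\pi \in \cA$ gives a homomorphism of $\cO_L$-algebras $\bT \to \cO_L$, with kernel $\frp_\pi$, say.

If $\frp_\pi$ and $\frp_{\pi'}$ lie in a common maximal ideal, then there is a prime of $\cO_L$ modulo which $a_v(\pi) \equiv a_v(\pi')$ for all $v \notin \Sigma$. The determinants of $r_{\pi, \iota}$ and $r_{\pi', \iota}$ also agree, so $\pi$ and $\pi'$ are congruent. Hence $\frp_\pi + \frp_{\pi'} = \bT$ whenever $\pi \in \cA_0$ and $\pi' \in \cA_1$. By the Chinese remainder theorem, there is an element $e \in \bT$ which acts as $0$ on $\cS(\chi)_\pi$ for $\pi \in \cA_0$, and as $1$ for $\pi \in \cA_1$.

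\medskip
\emph{Step 3: $e$ is diagonal.} The matrix $(e_{xy})$ of $e$ in the basis $(f_x)$ has entries in $\cO_L$. The operator $e$ is an idempotent, and is a polynomial in commuting self-adjoint operators. It is therefore an orthogonal projection, and
\begin{equation}\label{eqn_diagonal}
e_{xx} = \frac{\langle e f_x, f_x \rangle}{\langle f_x, f_x \rangle} = \frac{\| e f_x \|^2}{\| f_x \|^2} \in [0, 1].
\end{equation}
For $\gamma \in \Aut(\bC)$, the map $f \mapsto \gamma \circ f$ is a semilinear isomorphism $\cS(\chi) \to \cS(\gamma \circ \chi)$, which respects the bases and the operators $T_v$. So $(\gamma(e_{xy}))$ is the matrix of an idempotent polynomial in the Hecke operators on $\cS(\gamma \circ \chi)$. The same argument gives $\gamma(e_{xx}) \in [0, 1]$.

The algebraic integer $e_{xx}(1 - e_{xx})$ thus has all its conjugates in $[0, 1/4]$, and must be zero. By (\ref{eqn_diagonal}), either $e f_x = 0$ or $e f_x = f_x$. In other words, $e$ is multiplication by a function $\phi : X \to \{0, 1\}$, which we also view as a function on $G$.

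\medskip
\emph{Step 4: $\phi$ factors through the reduced norm.} Let $g \in G$ and $h \in U_u \diag(\varpi_u, 1) U_u$, and let $x \in X$ be the class of $gh$. Then $(T_u f_x)(g)$ is a non-empty sum of at most $q_u + 1$ elements of $\mu$. By Lemma \ref{lem_roots}, it is non-zero. Evaluating the identity $e T_u f_x = T_u e f_x$ at $g$ gives
\[ \phi(g) \, (T_u f_x)(g) = \phi(gh) \, (T_u f_x)(g), \]
so $\phi(g) = \phi(gh)$. The elements $h$ generate $\GL_2(E_u)$, so $\phi$ is right invariant under this group.

Let $G^1$ be the kernel of the reduced norm on $G$. Strong approximation \cite[Ch.~III, Th\'eor\`eme 4.3]{Vig80} shows that, for every $g \in G$,
\[ g G^1 = G^1 g \subset D^\times \, \SL_2(E_u) \, (g U g^{-1}) \, g = D^\times g \, \SL_2(E_u) \, U. \]
So $\phi$ is right invariant under $G^1$. It therefore factors through the reduced norm map from $G$ onto the finite group
\[ C = (\bA_E^\infty)^\times / \Nrd(D^\times Z U). \]

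\medskip
\emph{Step 5: $\phi$ is constant.} Write $\phi = \sum_\delta c_\delta \, (\delta \circ \Nrd)$, where $\delta$ runs over the characters of $C$. These are Hecke characters of $E$, because $\Nrd(D^\times)$ is the group of totally positive elements of $E$. Take $\pi \in \cA_1$ and a non-zero $f \in \cS(\chi)_\pi$. Then
\[ f = e f = \sum_\delta c_\delta \, (\delta \circ \Nrd) f. \]
The function $(\delta \circ \Nrd) f$ is an eigenfunction with the Hecke eigenvalues of $\pi \otimes \delta$. Since $\pi$ does not have CM, these systems of eigenvalues are distinct, and the functions are linearly independent. Hence $c_1 = 1$ and all other $c_\delta$ vanish. So $e = 1$, which contradicts the fact that $\cA_0$ is non-empty.
\end{proof}

\section{From one form to all forms}\label{sec_propagation}

In this section we prove Theorem \ref{thm_all_or_none}. We continue to fix $n \geq 2$. Call a prime \emph{small} if it is at most $2n + 2$, and call a place small if its residue characteristic is small. The primes $2$, $3$ and $5$ are always small.

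Given two forms, we will use soluble base change and three congruences to move both into one set $\cA$ as in Theorem \ref{thm_connected}. The set $\Sigma$ will consist of the small places and two auxiliary places $w_1, w_2$. The types at the small places make Theorem \ref{thm_small_p} available in small characteristic. The types at $w_1, w_2$ keep the residual images large in every characteristic.

We begin with this last point. The use of two auxiliary places linked by quadratic reciprocity comes from \cite[Proposition 6.1]{DW11} and its adaptation in \cite[\S 5.1]{NT22}.

\begin{lemma}\label{lem_image}
Let $E$ be a totally real field, and let $S$ be a finite set of finite places containing the small places and those ramified over $\bQ$. Let $w_1, w_2 \notin S$ be places of residue characteristics $p_1, p_2$, and let $t_1, t_2 > 2n+2$ be primes, with $p_1, p_2, t_1, t_2$ distinct. Suppose that for $i = 1, 2$ the prime ideal $w_i$ has a generator $\lambda_i$ which is a square at the infinite places, at the places of $S$, and at $w_{3-i}$.

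Let $\pi$ be a normalized form, unramified outside $S \cup \{ w_1, w_2 \}$, which has a type of order $t_i$ at $w_i$ for $i = 1, 2$. Then for every $p$ and $\iota$, the projective image of $\rbar_{\pi, \iota}$ is conjugate to $\PSL_2(\bF_{p^a})$ or $\PGL_2(\bF_{p^a})$ for some $p^a \geq 2n + 2$.
\end{lemma}
\begin{proof}
Write $\rbar = \rbar_{\pi, \iota}$, and choose $i$ with $p \notin \{ p_i, t_i \}$. Then $\rbar|_{G_{E_{w_i}}}$ is irreducible, and the projective image of inertia at $w_i$ has order $t_i > 5$. By Dickson's classification, the projective image of $\rbar$ is either dihedral or conjugate to $\PSL_2(\bF_{p^a})$ or $\PGL_2(\bF_{p^a})$. In the latter cases $t_i$ divides $p^a \pm 1$, and we are done.

Suppose then that it is dihedral. Its cyclic subgroup of index $2$ has order prime to $p$, and defines a quadratic character $\delta$ of $G_E$ on whose kernel $\rbar$ is reducible. The character $\delta$ is unramified at $w_i$, since $t_i$ is odd. It is non-trivial on $G_{E_{w_i}}$, since $\rbar$ is irreducible there. Viewing $\delta$ as a Hecke character, we get $\delta_{w_i}(\lambda_i) = -1$.

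We claim that $\delta$ is unramified at each finite place $v \notin S \cup \{ w_1, w_2 \}$. This is clear if $v \nmid p$. If $v | p$, then $p \geq 5$, the extension $E_v / \bQ_p$ is unramified, and $r_{\pi, \iota}$ is crystalline at $v$ with Hodge--Tate weights $\{0, 1\}$. The projective image of $I_{E_v}$ has order prime to $p$, so is cyclic. If $\delta$ ramified at $v$, this image would be generated by a reflection, and the two characters in $\rbar|_{I_{E_v}}$ would have a ratio of order $2$. By Fontaine--Laffaille theory \cite{FL82}, however, the ratio is $\omega^m$, where $\omega$ is a fundamental character of level $h = 2[E_v : \bQ_p]$ and $m = \sum_{j = 0}^{h-1} \pm p^j$. Since $0 < |2m| \leq 2 (p^h - 1)/(p - 1) < p^h - 1$, we have $\omega^{2m} \neq 1$. This proves the claim.

At every place $v \neq w_i$, therefore, either $\lambda_i$ is a square, or $\lambda_i$ is a unit and $\delta$ is unramified. So $\delta_v(\lambda_i) = 1$ for all $v \neq w_i$. This contradicts the product formula $\prod_v \delta_v(\lambda_i) = 1$.
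\end{proof}

The next lemma lets us introduce the same auxiliary place for two forms at once, as is also done in \cite{DP14}.

\begin{lemma}\label{lem_chebotarev}
Let $t \geq 7$ be a prime unramified in $E$, and let $M / E$ be a finite abelian extension unramified above $t$. Let $\pi_1, \pi_2$ be normalized forms over $E$, and let $\iota : \Qbar_t \to \bC$ be such that $\rbar_j = \rbar_{\pi_j, \iota}$ is large for $j = 1, 2$. Then there are infinitely many places $w$ of $E$, split completely in $M$, such that $q_w \equiv -1 \bmod t$ and $\rbar_j|_{G_{E_w}} \cong 1 \oplus \ebar$ for $j = 1, 2$.
\end{lemma}
\begin{proof}
The extension $E(\zeta_t) / E$ has degree $t - 1$ and is totally ramified above $t$. So there is $g \in G_M$ with $\ebar(g) = -1$. Let $\Gamma$ be the closed commutator subgroup of $G_E$; it fixes $M(\zeta_t)$. By Dickson's classification, we may assume that the projectivization $P_j$ of $\rbar_j$ takes values in $\PGL_2(k_j)$ and that $P_j(\Gamma) = \PSL_2(k_j)$, for some finite field $k_j$. Each coset of $\PSL_2(k_j)$ in $\PGL_2(k_j)$ contains an involution, since matrices of trace zero can have any determinant.

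We claim that there is $\gamma \in \Gamma$ such that $P_1(g \gamma)$ and $P_2(g \gamma)$ are both involutions. This is clear if $\Gamma$ surjects onto $\PSL_2(k_1) \times \PSL_2(k_2)$. Otherwise, since these groups are simple, Goursat's lemma shows that $P_1|_\Gamma$ and $P_2|_\Gamma$ have the same kernel $N$. The centralizer of $\PSL_2(k_j)$ in $\PGL_2(k_j)$ is trivial, so $\ker P_j$ is the kernel of the conjugation action of $G_E$ on $\Gamma / N$. Thus $\ker P_1 = \ker P_2$, and any $\gamma$ that works for $P_1$ works for $P_2$.

Each $\rbar_j(g \gamma)$ has trace $0$ and determinant $-1$, so has eigenvalues $1$ and $-1$. Now apply the Chebotarev density theorem to $g \gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_all_or_none}]
Let $\pi_1, \pi_2$ be non-CM forms over $F$. We must show that $\pi_1 \approx \pi_2$. Throughout the proof, $j$ ranges over $\{1, 2\}$.

\medskip
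\emph{Step 1: Steinberg representations at the small places.} Choose a prime $t_0 > 2n + 2$ and an isomorphism $\iota_0 : \Qbar_{t_0} \to \bC$ such that both $\rbar_{\pi_j, \iota_0}$ are large and both $r_{\pi_j, \iota_0}$ are potentially diagonalizable above $t_0$. All sufficiently large primes have these properties.

The characters $\ebar \det \rbar_{\pi_j, \iota_0}$ are totally even, so they cut out a totally real abelian extension of $F$. By Lemma \ref{lem_standard}(3), it lies in a soluble totally real extension $E_1 / F$ over which both $\rbar_{\pi_j, \iota_0}$ are unramified away from $t_0$, and are trivial at the small places and the places above $t_0$.

Proposition \ref{prop_prescribe}(b) now gives normalized forms $\pi'_j$ over $E_1$, with residual representations $\rbar_{\pi_j, \iota_0}|_{G_{E_1}}$, which are Steinberg at the small places and unramified elsewhere. By Lemma \ref{lem_standard}(2) and Theorem \ref{thm_large_p}, we have $\pi'_j \approx \pi_j$.

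\medskip
\emph{Step 2: the field $E$.} Fix a finite place $u_1$ of $E_1$ which is not small. We claim that there are arbitrarily large primes $t$ such that $q_v$ has even order modulo $t$ for every small place $v$ of $E_1$.

Choose $k \geq 3$ so that $2^{k-1}$ does not divide the residue degree over $\bQ$ of any small place. Consider the extensions of $\bQ(\zeta_{2^k})$ generated by $2^{1/4}$, and by $\sqrt{l}$ for each odd small prime $l$. The first is quadratic, since $\bQ(2^{1/4})$ is not abelian. Each of the others is ramified at an odd prime where the rest are not. So they are linearly disjoint quadratic extensions. By the Chebotarev density theorem, there are infinitely many primes $t \equiv 1 \bmod 2^k$ modulo which no small prime is a fourth power. The order of each small prime modulo such a $t$ is divisible by $2^{k-1}$, and the claim follows.

Fix such a prime $t_1 > \max(2n+2, q_{u_1} + 1)$, unramified in $E_1$, and an isomorphism $\iota_1 : \Qbar_{t_1} \to \bC$ for which both $\rbar_{\pi'_j, \iota_1}$ are large. Choose a soluble totally real extension of $E_1$ in which $u_1$ and the places above $t_1$ split completely, and whose completion above each small $v$ is unramified of degree half the order of $q_v$ modulo $t_1$. Let $E$ be its compositum with a real quadratic field, not contained in it, in which $t_1$, the small primes and the prime below $u_1$ all split.

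Let $\Sigma_0$ be the set of small places of $E$, and let $u$ be a place of $E$ above $u_1$. Then:
\begin{itemize}
\item $[E : \bQ]$ and $\# \Sigma_0$ are even;
\item $t_1$ is unramified in $E$, and $q_u + 1 < t_1$;
\item $q_v \equiv -1 \bmod t_1$ for every $v \in \Sigma_0$.
\end{itemize}
Replace $\pi'_j$ by its base change to $E$. For $v \in \Sigma_0$ it is still Steinberg, so $\rbar_{\pi'_j, \iota_1}|_{G_{E_v}}$ has semisimplification $1 \oplus \ebar^{-1} = 1 \oplus \ebar$.

\medskip
\emph{Step 3: the types of order $t_1$.} Let $S$ consist of $\Sigma_0$ and the places of $E$ ramified over $\bQ$. Choose an ideal $\mathfrak{m}$ supported on $S$ such that any element congruent to $1$ modulo $\mathfrak{m}$ is a square at each place of $S$. Let $H$ be the narrow ray class field of modulus $\mathfrak{m}$. A prime ideal which splits completely in $H$ has a generator that is a square at the infinite places and at the places of $S$.

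Apply Lemma \ref{lem_chebotarev} to the $\pi'_j$, with $t = t_1$ and $M = H$. We obtain a place $w_1 \notin S \cup \{u\}$, of residue characteristic $p_1 \neq t_1$, with such a generator $\lambda_1$. Fix a type $\chi_v$ of order $t_1$ at each $v \in \Sigma_0 \cup \{ w_1 \}$. Proposition \ref{prop_prescribe}(a) gives normalized forms $\pi''_j$, with $\rbar_{\pi''_j, \iota_1} \cong \rbar_{\pi'_j, \iota_1}$, which have these types and are unramified elsewhere. By Theorem \ref{thm_large_p}, $\pi''_j \approx \pi'_j$.

\medskip
\emph{Step 4: the type of order $t_2$.} Choose a prime $t_2 > \max(t_1, p_1)$, unramified in $E$, and an isomorphism $\iota_2 : \Qbar_{t_2} \to \bC$ for which both $\rbar_{\pi''_j, \iota_2}$ are large. Apply Lemma \ref{lem_chebotarev} to the $\pi''_j$, with $t = t_2$ and $M = H(\sqrt{\lambda_1})$. We obtain a place $w_2 \notin S \cup \{u\}$, of residue characteristic $p_2 \notin \{ p_1, t_1, t_2 \}$. It has a generator $\lambda_2$ which is a square at the infinite places and at $S$, and $\lambda_1$ is a square at $w_2$.

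The Hilbert symbol $(\lambda_1, \lambda_2)_v$ is trivial for every $v \neq w_1$: either one of the two entries is a square at $v$, or both are units and $v \nmid 2$. By Hilbert reciprocity it is trivial at $w_1$ as well. Since $\lambda_1$ is a uniformizer and $\lambda_2$ a unit at $w_1$, this says that $\lambda_2$ is a square at $w_1$. So $S$, $w_1$, $w_2$ satisfy the hypotheses of Lemma \ref{lem_image}.

Fix a type $\chi_{w_2}$ of order $t_2$, and put $\Sigma = \Sigma_0 \cup \{ w_1, w_2 \}$. Let $\cA$ be the set of normalized forms over $E$ which have type $\chi_v$ at each $v \in \Sigma$ and are unramified elsewhere. Proposition \ref{prop_prescribe}(a) gives forms $\pi'''_j \in \cA$ with $\rbar_{\pi'''_j, \iota_2} \cong \rbar_{\pi''_j, \iota_2}$. By Theorem \ref{thm_large_p}, $\pi'''_j \approx \pi''_j$.

\medskip
\emph{Step 5: moving inside $\cA$.} Lemma \ref{lem_image} applies to every element of $\cA$. In particular, none has CM. All the hypotheses of Theorem \ref{thm_connected} now hold, so $\pi'''_1$ and $\pi'''_2$ are joined by a chain of congruences in $\cA$. It suffices to show that $\pi \approx \pi'$ whenever $\pi, \pi' \in \cA$ satisfy $\rbar_{\pi, \iota} \cong \rbar_{\pi', \iota}$ for some $\iota : \Qbar_p \to \bC$.

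Neither form has a twist of the Steinberg representation as a local component. If $p > 2n + 2$, both are therefore potentially diagonalizable above $p$. The residual representation is large by Lemma \ref{lem_image}, so Theorem \ref{thm_large_p} applies. If $p$ is small, then both forms are supercuspidal at every place above $p$. Lemma \ref{lem_image} gives the required condition on the image, so Theorem \ref{thm_small_p} applies. In both cases $\pi \approx \pi'$.
\end{proof}

\section{Automorphy of one symmetric power}\label{sec_seed}

We now construct a single form which lifts. We use two theorems about residually reducible representations. In both, $K$ is a CM field with maximal totally real subfield $K^+$ and complex conjugation $c$, and $\iota : \Qbar_p \to \bC$ is an isomorphism. The first is the special case of \cite[Theorem 6.11]{Tho24} stated in the introduction to that paper.

\begin{theorem}[Thorne]\label{thm_level_raising}
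Suppose that $p$ is odd, that $K / K^+$ is unramified at all finite places, and that $K$ contains an imaginary quadratic field $K_0$ in which $p$ splits. Let $n = n_1 + n_2$, and let $\pi_i$ be a conjugate self-dual cuspidal automorphic representation of $\GL_{n_i}(\bA_K)$ for $i = 1, 2$. Suppose that $\pi = \pi_1 \boxplus \pi_2$ is regular algebraic and $\iota$-ordinary, and that the following hold.
\begin{enumerate}
\item The weights of $\pi_1$ and $\pi_2$ at an embedding $K \to \bC$ depend only on its restriction to $K_0$, and $\pi$ is ramified only above primes which split in $K_0$.
\item There are a place $w_0$, of residue characteristic $q \neq p$, and unramified characters $\xi_1, \xi_2$ of $K_{w_0}^\times$ such that $\pi_{i, w_0} \cong \St_{n_i}(\xi_i)$ and $\iota^{-1}(\xi_1 \xi_2^{-1} |\cdot|^{-n/2})$ is residually trivial. At the places above $q$ other than $w_0$ and $w_0^c$, $\pi$ is unramified.
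\item For infinitely many places $w$ of $K$ of degree one over $\bQ$, no ratio of two Jordan--H\"older factors of $\rbar_{\pi, \iota}|_{G_{K_w}}$ is equal to $\ebar$.
\end{enumerate}
Then there is an $\iota$-ordinary RACSDC representation $\Pi$ of $\GL_n(\bA_K)$ such that $\rbar_{\Pi, \iota} \cong \rbar_{\pi, \iota}$ and $\Pi_{w_0}$ is an unramified twist of $\St_n$.
\end{theorem}

\begin{theorem}[Allen--Newton--Thorne, {\cite[Theorem 1.1]{ANT20}}]\label{thm_reducible}
Suppose that $p > 3$ and $p \nmid n$. Let $\rho : G_K \to \GL_n(\Qbar_p)$ be continuous, semisimple, almost everywhere unramified, and ordinary of some weight, with $\rho^c \cong \rho^\vee \epsilon^{1-n}$. Suppose that the following hold.
\begin{enumerate}
\item We have $\rhobar \cong \bigoplus_j \rhobar_j$, where $\rhobar_j^c \cong \rhobar_j^\vee \ebar^{1-n}$ and the restrictions of the $\rhobar_j$ to $G_{K(\zeta_p)}$ are irreducible and pairwise non-isomorphic.
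\item We have $K \not\subset K^+(\zeta_p)$, and $\zeta_p$ does not lie in the field cut out by $\ad \rhobar$.
\item The representation $\rhobar$ is not induced from a proper subgroup of $G_K$, and its image has no quotient of order $p$.
\item There is a place $w_0 \nmid p$ such that the semisimplification of $\rho|_{G_{K_{w_0}}}$ is an unramified twist of $\bigoplus_{i = 0}^{n-1} \epsilon^i$.
\item There is an $\iota$-ordinary RACSDC representation $\Pi$ such that $\rbar_{\Pi, \iota} \cong \rhobar$ and $\Pi_{w_0}$ is an unramified twist of $\St_n$.
\end{enumerate}
Then $\rho \cong r_{\Pi', \iota}$ for some RACSDC representation $\Pi'$.
\end{theorem}

\begin{proposition}\label{prop_seed}
Let $n \geq 3$, and assume $\SP_{n-1}$. Then every totally real field $F$ has a soluble totally real extension $E$ over which there is a non-CM form $\sigma$ such that $\Sym^{n-1} r_{\sigma, \iota}$ is automorphic.
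\end{proposition}
\begin{proof}
\emph{Step 1: a theta series.} Let $A$ be the elliptic curve $y^2 = x^3 - x$, which has CM by $K_0 = \bQ(\sqrt{-1})$ and good reduction away from $2$. By Lemma \ref{lem_standard}(3), we can choose $E$ so that $A$ has good reduction everywhere over $E$, and the places above $2$ split in $K = E K_0$. Then $K / E$ is unramified at all finite places. The curve $A$ determines an everywhere unramified Hecke character $\Psi$ of $K$ with $\Psi \Psi^c = |\cdot|^{-1}$, and a normalized, everywhere unramified CM form $\pi_A$ over $E$.

Choose a prime $p \equiv 1 \bmod 4$, unramified in $K$, with $p > n^2 + 1$. Fix $\iota : \Qbar_p \to \bC$, and let $\psi = r_{\Psi, \iota}$. Then
\[ r_{\pi_A, \iota} = \Ind_{G_K}^{G_E} \psi, \qquad \psi \psi^c = \epsilon^{-1}. \]
As $p$ splits in $K_0$, the form $\pi_A$ is $\iota$-ordinary and $\psi$ takes values in $\bZ_p^\times$. Above one of the two $p$-adic places of $K_0$, the pair $(\psi, \psi^c)$ restricts to inertia as $(1, \epsilon^{-1})$; above the other, it restricts as $(\epsilon^{-1}, 1)$. Since $p$ is unramified in $K$, it follows that
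\[ (\psibar, \psibar^c) : G_K \to \bF_p^\times \times \bF_p^\times \]
is surjective. Put $\eta = \psibar / \psibar^c$. Considering the pairs $(a, 1)$, $(a, a^{-1})$ and $(a, a)$, we find:
\begin{enumerate}
\item[(a)] $\eta$ has order $p - 1 > n^2$;
\item[(b)] $\eta|_{G_{K(\zeta_p)}}$ has order $(p-1)/2 > n$;
\item[(c)] there is $g \in G_K$ with $\eta(g) = 1$ and $\ebar(g) \neq 1$.
\end{enumerate}
Moreover $K \not\subset E(\zeta_p)$, because $E(\zeta_p) / E$ is totally ramified above $p$. Together with (b), this shows that $\rbar = \rbar_{\pi_A, \iota}$ is irreducible on $G_{E(\zeta_p)}$.

Choose a prime $q \neq p$ which splits completely in the field cut out by $\rbar$; this field contains $K$. Let $v_0$ be a place of $E$ above $q$, and let $w_0$ be a place of $K$ above $v_0$. By Proposition \ref{prop_prescribe}(a), there is an $\iota$-ordinary normalized form $\sigma$ over $E$, with $\rbar_{\sigma, \iota} \cong \rbar$, which is Steinberg at $v_0$ and unramified elsewhere. Having a Steinberg component, it is non-CM. Put $\rho = \Sym^{n-1} r_{\sigma, \iota}|_{G_K}$. Then
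\[ \rhobar \cong \bigoplus_{j = 0}^{n-1} \rhobar_j, \qquad \rhobar_j = \psibar^{\,n-1-j} (\psibar^c)^j = \psibar^{\,n-1} \eta^{-j}. \]

\medskip
\emph{Step 2: raising the level.} By $\SP_{n-1}$, the lifting $\Sym^{n-2} \sigma$ exists. Let $\tau$ be its base change to $K$. It is conjugate self-dual, since $\sigma$ is self-dual and $\tau^c \cong \tau$. It is cuspidal, since $\tau_{w_0} \cong \St_{n-1}$. The character $\Theta = \Psi |\cdot|^{1/2}$ satisfies $\Theta \Theta^c = 1$, so
\[ \pi_1 = \tau \otimes \Theta \quad \text{and} \quad \pi_2 = \Theta^{1-n} \]
are conjugate self-dual and cuspidal. We check the hypotheses of Theorem \ref{thm_level_raising} for $\pi = \pi_1 \boxplus \pi_2$.

At each embedding $K \to \bC$, the exponent of $\Theta$ is $s = \pm 1/2$, with the sign depending only on the restriction to $K_0$. The infinitesimal characters of $\pi_1$ and $\pi_2$ there are
\[ \left\{ \tfrac{n-2}{2} + s, \tfrac{n-4}{2} + s, \dots, \tfrac{2-n}{2} + s \right\} \quad \text{and} \quad \{ (1-n) s \}. \]
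Their union is $\{ \frac{n-1}{2}, \dots, \frac{1-n}{2} \}$. So $\pi$ is regular algebraic of weight $0$, and
\begin{equation}\label{eqn_sum}
r_{\pi, \iota} \cong \left( \Sym^{n-2} r_{\sigma, \iota}|_{G_K} \otimes \psi \right) \oplus (\psi^c)^{n-1}.
\end{equation}
In particular, $\rbar_{\pi, \iota} \cong \rhobar$.

The representation $\pi$ is unramified outside $\{ w_0, w_0^c \}$. Let $w | p$, and normalize the valuation so that $q_w$ has valuation $1$. The crystalline Frobenius eigenvalues of $r_{\sigma, \iota}$ at $w$ have valuations $0$ and $1$. So do those of $\psi$ and $\psi^c$, in some order. In either order, the eigenvalues for (\ref{eqn_sum}) have valuations $0, 1, \dots, n-1$. Thus $\pi$ is $\iota$-ordinary.

Hypothesis (1) is now clear. In (2) we have $\xi_1 = \Theta_{w_0}$ and $\xi_2 = \Theta_{w_0}^{1-n}$, so
\[ \xi_1 \xi_2^{-1} |\cdot|^{-n/2} = \Psi_{w_0}^n. \]
This is residually trivial, because $\psibar$ is trivial at $w_0$. Hypothesis (3) follows from (c) and the Chebotarev density theorem, as each ratio $\rhobar_i / \rhobar_j$ is a power of $\eta$. We obtain an $\iota$-ordinary RACSDC representation $\Pi$ with $\rbar_{\Pi, \iota} \cong \rhobar$, such that $\Pi_{w_0}$ is an unramified twist of $\St_n$.

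\medskip
\emph{Step 3: automorphy lifting.} We apply Theorem \ref{thm_reducible} to $\rho$. It is ordinary, because $\sigma$ is $\iota$-ordinary. It satisfies $\rho^c \cong \rho \cong \rho^\vee \epsilon^{1-n}$, because $\det r_{\sigma, \iota} = \epsilon^{-1}$.

Hypothesis (1) follows from (b) and the identity $\rhobar_j \rhobar_j^c = \ebar^{1-n}$. We have seen that $K \not\subset E(\zeta_p)$, and $\ad \rhobar$ cuts out the same field as $\eta$, so (2) follows from (c). Hypothesis (4) holds because $\sigma_{v_0}$ is Steinberg, and (5) was proved in Step 2.

It remains to check (3), for which we follow \cite{NT21a}. The image of $\rhobar$ has order prime to $p$. Suppose that $\rhobar \cong \Ind_{G_L}^{G_K} \beta$ with $1 < [L : K] \leq n$. By Frobenius reciprocity, each of the $n$ characters $\rhobar_j|_{G_L}$ embeds in $\beta$. Since $\dim \beta < n$, two of them coincide. So $\eta^m$ is trivial on $G_L$ for some $0 < m < n$, and $\eta$ has order less than $n^2$. This contradicts (a).

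Therefore $\rho$ is automorphic, and $\sigma$ lifts by Lemma \ref{lem_standard}(2).
\end{proof}

\section{The end of the proof}\label{sec_end}

\begin{theorem}\label{thm_SP}
The assertion $\SP_n$ holds for every $n \geq 2$.
\end{theorem}
\begin{proof}
The case $n = 2$ is trivial. Let $n \geq 3$, assume $\SP_{n-1}$, and let $\pi$ be a non-CM form over a totally real field $F$. Proposition \ref{prop_seed} gives a soluble totally real extension $E / F$ and a non-CM form over $E$ which lifts. By Theorem \ref{thm_all_or_none}, applied over $E$, the form $\pi_E$ lifts. By Lemma \ref{lem_standard}(2), so does $\pi$.
\end{proof}

Theorem \ref{thm_main} also covers weights of mixed parity, for which no twist of $\pi$ is regular algebraic. The passage to this generality was known before \cite{NT22}, and we quote it just as that paper does.

\begin{proof}[Proof of Theorem \ref{thm_main}]
By \cite[Theorem 8.1]{Tho24}, the assertions $\SP_n$ imply that the symmetric power liftings exist for every non-CM cuspidal automorphic representation $\pi$ of $\GL_2(\bA_F)$ with $F$ totally real and $\pi_\infty$ essentially square-integrable. These liftings are cuspidal, and are compatible with the local Langlands correspondence at every place. So the result follows from Theorem \ref{thm_SP}.
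\end{proof}

We also recover the complement over CM fields recorded at the end of \cite{NT22}. Let $K$ be a CM field, and let $\pi$ be a regular algebraic, essentially conjugate self-dual, cuspidal automorphic representation of $\GL_2(\bA_K)$ which is not automorphically induced from a quadratic extension. Then the conclusion of Theorem \ref{thm_main} holds for $\pi$. Indeed, a twist of $\pi$ is RACSDC \cite[Lemma 4.1.4]{CHT08}, and for RACSDC representations this conclusion follows from $\SP_n$ by \cite[Proposition 7.6]{CT17}.

\end{document}
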